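\documentclass[a4paper,twoside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\upshape(\theenumi)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\stX}{\mathscr{X}}
\newcommand{\stY}{\mathscr{Y}}
\newcommand{\stZ}{\mathscr{Z}}
\newcommand{\stP}{\mathscr{P}}
\newcommand{\oX}{\overline{X}}
\newcommand{\ostX}{\overline{\mathscr{X}}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
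\newcommand{\sB}{\mathcal{B}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\LR}{{\upshape LR}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\title[Compactification of Artin stacks]{Compactification of Artin stacks\\ with moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nagata's compactification theorem for Artin stacks with good moduli
spaces. In characteristic zero, a stack of finite type with affine diagonal and
separated good moduli space is the complement of a Cartier divisor in a stack
with proper good moduli space. A smooth stack has a smooth compactification with
simple normal crossings boundary. Over any noetherian base, the same method
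compactifies every stack that is \'etale-locally a GIT quotient over a separated
moduli space, and it does so without increasing the maximal dimension of the
stabilizers. The stack is not required to be a global quotient, to be reduced or
to have a stable point.
\end{abstract}

\maketitle

\section*{Introduction}

Many arguments in algebraic geometry begin by compactifying. For separated
schemes and algebraic spaces of finite type this is always possible, by the
theorems of Nagata~\cite{Nag62} and of Conrad, Lieblich and
Olsson~\cite{CLO12}. Moduli problems, however, are stacks, and to compactify a
stack one also has to extend its stabilizer groups across the boundary.

When the stabilizers are finite, the stack has a coarse moduli space by the
theorem of Keel and Mori~\cite{KM97,Ryd13}, and one can hope for a proper
compactification. Rydh has constructed one for separated Deligne--Mumford stacks
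in characteristic zero, and for strictly tame Deligne--Mumford stacks in general,
using \'etalification by stacky blow-ups~\cite{Ryd11b}. For quotient stacks with
quasi-projective coarse space, see also Kresch~\cite{Kre09}.

Stacks of semistable objects have stabilizers of positive dimension and are
almost never separated. For them, the coarse moduli space is replaced by Alper's
good moduli space or, in positive and mixed characteristic, by his adequate
moduli space~\cite{Alp13,Alp14}. Such a stack plays the role of a separated
(resp.\ proper) space when its moduli space is separated (resp.\ proper). In this
paper we show that Nagata's theorem holds in this setting. In characteristic zero
the result is as follows (Theorem~\ref{T:char0}).

\begin{theorem*}
Let $\stX$ be an algebraic stack with affine diagonal, of finite type over a
field of characteristic zero. Then $\stX$ has a separated good moduli space if
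and only if it is the complement of an effective Cartier divisor in a stack
$\ostX$ of finite type with affine diagonal and \emph{proper} good moduli space.
If $\stX$ is smooth, then $\ostX$ can be chosen smooth with simple normal
crossings boundary.
\end{theorem*}

By the existence theorem of Alper, Halpern-Leistner and Heinloth~\cite{AHH23},
the stacks in question are exactly those that are $\Theta$-reductive and
S-complete.

To state the general result, we say that $\stX\to X$ is a \emph{locally reductive
moduli space}, or \LR{} \emph{moduli space}, if it is of finite type and
\'etale-locally on $X$ of the form $[\Spec A/\GL_r]\to\Spec A^{\GL_r}$. This is
an adequate moduli space. The class contains all good moduli spaces with affine
diagonal, by a theorem of Alper, Hall and Rydh~\cite{AHR19}. It also contains all
Keel--Mori quotients and all GIT quotients (Proposition~\ref{P:examples}). Our
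main result is Theorem~\ref{T:main}.

\begin{theorem*}
Let $S$ be a noetherian algebraic space and let $\stX$ be an algebraic stack of
finite type over $S$ with an \LR{} moduli space $X$ that is separated over $S$.
Then there is an \LR{} moduli space $\ostX\to\oX$ and an open immersion
$X\subseteq\oX$ such that:
\begin{enumerate}
\item $\oX$ is proper over $S$ and $\stX=\ostX\times_{\oX}X$;
\item $X$ is the complement of an effective Cartier divisor whose pull-back to
$\ostX$ is an effective Cartier divisor; and
\item if the stabilizers of $\stX$ have dimension at most $d$, then so do the
stabilizers of $\ostX$.
\end{enumerate}
The space $\oX$ can be obtained from any given compactification of $X$ by a
blow-up with center outside $X$.
\end{theorem*}

There is also a version for morphisms, and any two compactifications are
dominated by a third (Theorem~\ref{T:morphisms}). If $X$ is proper over an open
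subspace of $S$, the theorem produces an integral model of $\stX$ over all of
$S$. For $d=0$, the stack $\ostX$ is proper (Corollary~\ref{C:finite}). In
characteristic zero this recovers Rydh's compactification of Deligne--Mumford
stacks. In positive characteristic our $\ostX$ is not asserted to be tame or
Deligne--Mumford, so we do not recover the finer results of~\cite{Ryd11b}.

Two features of the statement are unavoidable. The blow-up is needed even when
$X$ is quasi-affine (Example~\ref{E:blowup}). In characteristic $p$, a stack with
a good moduli space need not have a compactification with a good moduli space
(Example~\ref{E:wild}), so adequate moduli spaces have to be allowed.

For a global quotient stack, a compactification is provided by geometric
invariant theory. But $\stX$ need not be a global quotient, and it does not
suffice to know that it becomes one on an \'etale cover $U\to X$. The cover is
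not finite and does not extend across the boundary. Moreover, local extensions of
$\stX$ are far from unique and have no reason to agree on overlaps.

Our solution is to order the local presentations. Near the boundary, we compare
the distance from a point of $U$ to the edge of $U$ with powers of the equation
of the boundary. Discarding the points that are too close to the edge leaves a
\emph{finite} \'etale cover, provided that no point of the fiber is near the
cut-off. Finitely many cut-offs suffice, and the resulting covers are
\emph{nested} (Proposition~\ref{P:nested}). They give presentations of $\stX$ in
which each one refines all the preceding ones. The stack can then be extended
over one chart at a time, because the part already constructed is a quotient
stack on the next chart.

The topological model for this argument is the refinement of an open cover by
barycentric subdivision. The algebraic ingredients have the following sources.
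The saturated $\Proj$ of \S\ref{S:LR} is due to Edidin and Rydh~\cite{ER21}. The
space of open and closed subschemes of a cover is the device used in the proof of
the Keel--Mori theorem, cf.~\cite[Prop.~6.11]{Ryd13}. Gluing along \'etale
neighborhoods is taken from~\cite{Ryd11a}. The idea of reducing stabilizers by
blowing up and passing to the semistable locus goes back to Kirwan~\cite{Kir85}
and was carried out for stable good moduli spaces in~\cite{ER21}. Those arguments
rest on linear reductivity and blow up fixed loci. We use other centers, which
work in every characteristic.

\subsection*{Assumptions and terminology}
All algebraic spaces and stacks are noetherian, that is, locally noetherian,
quasi-compact and quasi-separated. In particular, \'etale morphisms are of finite
type. A vector bundle is a locally free sheaf of constant finite rank. If
$\stY\to W$ and $V\to W$ are morphisms, we write $\stY_V=\stY\times_W V$. We
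freely use that a quasi-coherent sheaf is the union of its coherent subsheaves
and that coherent sheaves extend from open substacks~\cite[15.4, 15.5]{LMB00}.

\subsection*{Structure of the article}
In \S\ref{S:LR} we introduce \LR{} moduli spaces and the saturated $\Proj$. In
\S\ref{S:models} we define models of a stack over a partial compactification of
its moduli space and show how to glue, blow up and extend them. The nested charts
are constructed in \S\ref{S:nested}. In \S\ref{S:extension} we use them to extend
the stack across the boundary, and in \S\ref{S:stabilizers} we bound the
stabilizers of the extension. The compactification theorems are deduced in
\S\ref{S:compactification}, which ends with the two examples.

\section{Locally reductive moduli spaces}\label{S:LR}

The word ``fundamental'' is borrowed from~\cite{AHR19}. Except in
Theorem~\ref{T:morphisms}, the stack $W$ below will be an algebraic space.

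\begin{definition}
Let $\pi\colon\stX\to W$ be a morphism of finite type between algebraic stacks.
\begin{enumerate}
\item A vector bundle $E$ of rank $r$ on $\stX$ is \emph{fundamental} (over $W$)
if the induced morphism $\stX\to B\GL_r\times W$ is affine. Equivalently, the
frame bundle $Y$ of $E$ is affine over $W$. Then $\stX=[Y/\GL_r]$.
\item $\pi$ is \emph{locally fundamental} if $\stX_{W'}$ has a fundamental bundle
for some representable, \'etale and surjective $W'\to W$.
\item $\pi$ is an \LR{} \emph{morphism} if it is locally fundamental and
$\sO_W=\pi_*\sO_{\stX}$. If, in addition, $W$ is an algebraic space, then $\pi$
is an \LR{} \emph{moduli space}.
\end{enumerate}
\end{definition}

The property of being a fundamental bundle is stable under base change on $W$ and
can be checked \'etale-locally on $W$. It is preserved by pull-back along affine
morphisms of finite type. A locally fundamental morphism has affine diagonal.

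\begin{lemma}\label{L:summand}
A vector bundle that has a fundamental bundle as a direct summand is fundamental.
\end{lemma}
\begin{proof}
Let $E$ be fundamental of rank $r$ and let $E'$ have rank $s$. Since $B\GL_s$ has
affine diagonal, the morphism $\stX\to B\GL_r\times B\GL_s\times W$ is affine.
The direct sum morphism $B\GL_r\times B\GL_s\to B\GL_{r+s}$ is also affine,
because its fiber is the scheme of idempotent matrices of rank $r$.
\end{proof}

The same affine morphism shows that a product of two locally fundamental
morphisms is locally fundamental. The following is the input that we need from
invariant theory.

\begin{theorem}[{\cite{Ses77}, \cite[Thms.~5.3.1, 6.3.3, 9.1.4, 9.7.5]{Alp14}}]
\label{T:invariants}
If $\pi\colon\stX\to W$ is locally fundamental and $\sA$ is a quasi-coherent
$\sO_{\stX}$-algebra of finite type, then $\pi_*\sA$ is an $\sO_W$-algebra of
finite type. An \LR{} moduli space is an adequate moduli space. In particular, it
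is surjective and universally closed, and it is a good moduli space in
characteristic zero. If $\stX$ is of finite type over an algebraic space $S$,
then so is its \LR{} moduli space.
\end{theorem}

\begin{proposition}\label{P:examples}
Let $\stX$ be of finite type over an algebraic space $S$. A morphism
$\pi\colon\stX\to X$ over $S$ is an \LR{} moduli space in each of the following
cases:
\begin{enumerate}
\item $\stX$ has affine diagonal and $\pi$ is a good moduli space;
\item $\stX$ has finite inertia and $\pi$ is its coarse moduli space; or
\item $\stX=[Y/G]$, where $G\subseteq\GL_{r,S}$ is a closed reductive subgroup
and $q\colon Y\to X$ is affine and invariant with $\sO_X=(q_*\sO_Y)^G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Case (i) is~\cite[Thm.~6.1]{AHR19}. Case (iii) holds since $\GL_{r,S}/G$ is
affine over $S$~\cite[Thm.~9.4.1]{Alp14}. In case (ii) we work \'etale-locally on
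$X$. By the proof of~\cite[Thm.~6.12]{Ryd13}, we can assume that $X$ is affine
and that there is a finite flat presentation $q\colon V\to\stX$ of constant
degree with $V$ affine. The stabilizers act faithfully on $q_*\sO_V$, so its
frame bundle is an algebraic space. This space has a finite flat cover by an
affine scheme and is therefore affine.
\end{proof}

The next lemma is a variant of~\cite[Prop.~3.4]{ER21}.

\begin{lemma}[Saturated $\Proj$]\label{L:proj}
Let $\pi\colon\stZ\to W$ be locally fundamental and let $\sA$ be a graded
$\sO_{\stZ}$-algebra of finite type. Let $P=\Proj_W(\pi_*\sA)$ and let
$\stP\subseteq\Proj_{\stZ}(\sA)$ be the open substack on which
$\pi^*\pi_*\sA\to\sA$ defines a morphism to $P$. Then
$\stP\to\stZ\times_W P$ is affine and $\stP\to P$ is an \LR{} morphism.
\end{lemma}
\begin{proof}
The algebra $\pi_*\sA$ is of finite type by Theorem~\ref{T:invariants}. The
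construction commutes with flat base change, so we can assume that $W$ is affine.
Let $f\in\Gamma(\stZ,\sA)$ be homogeneous of positive degree. The preimage of
$D_+(f)\subseteq P$ is $\Spec_{\stZ}\sA_{(f)}$. It is affine and of finite type
over $\stZ$, hence over $\stZ\times_W D_+(f)$, and its ring of global functions
is $\Gamma(\stZ,\sA)_{(f)}$. Thus $\stP\to\stZ\times_W P$ is affine and $\sO_P$
is the push-forward of $\sO_{\stP}$. Fundamental bundles therefore pull back to
fundamental bundles.
\end{proof}

Recall that a graded algebra of finite type has a Veronese subalgebra that is
generated in degree one over its part of degree zero.

\begin{construction}\label{C:closure}
Let $\pi\colon\stZ\to W$ be locally fundamental, let $W_0\subseteq W$ be open and
let $\stY_0\to\stZ_{W_0}$ be affine and of finite type. Let $\sB$ be the
push-forward of $\sO_{\stY_0}$ to $\stZ$. Choose a coherent submodule
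$M\subseteq\sB$ that contains $1$ and generates the algebra $\sB$ over $W_0$. Put
\[
\sA=\bigoplus_{m\geq0}M^mt^m\subseteq\sB[t],
\]
where $M^0$ is the image of $\sO_{\stZ}$, and let $\stP\to P$ be the \LR{}
morphism of Lemma~\ref{L:proj}. The element $t$ is a global section of $\sA_1$,
and over $W_0$ we have $\sA_{(t)}=\sB$. Hence $\stY_0$ is the preimage in $\stP$
of the open substack $D_+(t)\cap P_{W_0}$.
\end{construction}

\section{Models and admissible blow-ups}\label{S:models}

\begin{setup}\label{SE:main}
In \S\S\ref{S:models}--\ref{S:stabilizers}, we fix an algebraic space $\oX$, an
effective Cartier divisor $D\subseteq\oX$ with complement $X$, and an \LR{}
moduli space $\stX\to X$. We write $\varpi$ for a local equation of $D$. If $T$
is a stack over $\oX$, then its \emph{interior} $T^\circ$ is the preimage of $X$
and its \emph{boundary} $\partial T$ is the preimage of $D$. A coherent ideal on
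$T$ is \emph{admissible} if it is the unit ideal on $T^\circ$, and an
\emph{admissible blow-up} is a blow-up in such an ideal.
\end{setup}

The preimage of $D$ in an admissible blow-up of $\oX$ is again an effective
Cartier divisor. A composition of admissible blow-ups of algebraic spaces is an
admissible blow-up~\cite[5.1.4]{RG71}. An admissible blow-up of an open subspace
of $\oX$ extends to $\oX$, by taking the closure of its center. The phrase
``after an admissible blow-up'' means that we replace $\oX$ with such a blow-up
and every space \'etale over $\oX$ with its pull-back. This does not change any
interiors.

Let $V$ be \'etale over $\oX$. A \emph{fractional ideal} on $V$ is a coherent
subsheaf $J\subseteq\sO_V(*D)=\bigcup_N\sO_V(ND)$ that equals $\sO_V$ on
$V^\circ$. For large $N$, the sheaf $J(-ND)$ is an admissible ideal. Hence
$\Bl_JV=\Proj(\bigoplus_m J^m)$ is an admissible blow-up of $V$. It is an
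isomorphism wherever $J=\sO_V$.

\begin{definition}
Let $W$ be an algebraic space that is \'etale over $\oX$.
\begin{enumerate}
\item A \emph{chart} of $W$ is an \'etale morphism of algebraic spaces $V\to W$
such that $\partial V\to\partial W$ is an open immersion. We identify
$\partial V$ with its image.
\item A \emph{model} over $W$ is an \LR{} moduli space $\stY\to W$, together with
an isomorphism $\stY^\circ\cong\stX_{W^\circ}$ over $W^\circ$, such that
$\stY^\circ$ is schematically dense in $\stY$.
\end{enumerate}
\end{definition}

\subsection*{Gluing}
Let $V\to W$ be a chart and let $W_0\subseteq W$ be an open subspace containing
$W^\circ$ and $\partial W\setminus\partial V$. Then $V\to W$ is an \emph{\'etale
neighborhood} of $W\setminus W_0$, that is, it is an isomorphism over this closed
subset with its reduced structure. We use two facts about \'etale neighborhoods
of algebraic stacks~\cite[Thms.~A and~C]{Ryd11a}. Firstly, coherent sheaves on a
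stack $\stY$ over $W$ are equivalent to pairs of coherent sheaves on $\stY_{W_0}$
and $\stY_V$ with an isomorphism over $V\times_WW_0$. Secondly, the pushout of an
open immersion and an \'etale morphism exists, and it is covered by the resulting
open substack and an \'etale neighborhood of its complement.

\begin{lemma}\label{L:glue}
In the situation above, a model over $W_0$ and a model over $V$, together with an
isomorphism of models over $V\times_WW_0$, glue to a model over $W$.
\end{lemma}
\begin{proof}
Let $\stY_0$ and $\stY_1$ be the two models and let $\stY\to W$ be their pushout
along the common restriction. Then $\stY_{W_0}=\stY_0$. The morphism
$\stY_1\to\stY_V$ is an isomorphism over $W_0$, and its source and target are
\'etale neighborhoods of $\stY\setminus\stY_0$. It is thus an isomorphism. The
conditions on a model are \'etale-local on $W$.
\end{proof}

\begin{lemma}\label{L:transport}
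Let $V\to W$ be a chart and let $\stY\to W$ be a model.
\begin{enumerate}
\item Two coherent sheaves on $\stY^\circ$ and $\stY_V$, identified over
$\stY_V^\circ$, are induced by a coherent sheaf on $\stY$.
\item Every admissible ideal on $\stY_V$ is the pull-back of an admissible ideal
on $\stY$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases, we first glue over the open subspace
$W^\circ\cup\partial V\subseteq W$. In (i) we then extend the coherent sheaf. In
(ii) we take the schematic closure of the closed substack, which is still
supported on the boundary.
\end{proof}

\subsection*{Modification and extension of models}

\begin{definition}
A \emph{modification} of a model $\stY\to W$ consists of an admissible blow-up
$W'\to W$, a model $\stY'\to W'$ and an affine $W'$-morphism
$\stY'\to\stY\times_WW'$ that is the identity on the interior. The modification
\emph{neutralizes} an admissible ideal $\sI\subseteq\sO_{\stY}$ if
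$\sI\sO_{\stY'}$ is invertible and some positive tensor power of it is pulled
back from $W'$.
\end{definition}

Modifications can be composed and pulled back to charts. The pull-back of a
fundamental bundle along a modification is fundamental.

\begin{lemma}\label{L:blowup}
Any finite set of admissible ideals on a model $\pi\colon\stY\to W$ is
neutralized by a modification $\stY'$. For a single ideal $\sI$, we can take
$\stY'$ to be an open substack of $\Bl_{\sI}\stY$.
\end{lemma}
\begin{proof}
An ideal that has been neutralized remains so after further modifications, so it
is enough to treat one ideal. Apply Lemma~\ref{L:proj} to $\bigoplus_m\sI^m$. For
sufficiently divisible $m$, the space $P$ is the blow-up of $W$ in the admissible
ideal $J=\pi_*\sI^m$, and $\sI^m\sO_{\stP}$ is the pull-back of $J\sO_P$. Over
$W^\circ$, the morphism $\stP\to P$ is identified with $\pi$. The Rees algebra
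has no $\varpi$-torsion, so $\stP\to P$ is a model.
\end{proof}

\begin{lemma}\label{L:flatten}
Let $\stY\to W$ be a model, let $V\to W$ be a chart and let $G$ be a coherent
sheaf on $\stY_V$ that is a vector bundle on the interior. Then there is a
modification $\stY'$ of $\stY$ such that the pull-back of $G$ to
$\stY'\times_WV$, modulo its $\varpi$-power torsion, is a vector bundle.
\end{lemma}
\begin{proof}
Let $r$ be the rank of $G$ on the interior. The $r$th Fitting ideal of $G$ is
admissible. By Lemmas~\ref{L:transport}~(ii) and~\ref{L:blowup}, it becomes
invertible on a modification of $\stY$. The pull-back of $G$ modulo torsion is
then locally generated by $r$ elements~\cite[\S5.4]{RG71}. As it has rank $r$ on
a schematically dense open substack, it is locally free.
\end{proof}

Models that are global quotients are easy to extend.

\begin{lemma}\label{L:extend}
Let $V$ be \'etale over $\oX$ and let $V_0\subseteq V$ be an open subspace
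containing $V^\circ$. Let $\stY_0\to V_0$ be a model with a fundamental bundle
$F_0$. Then there is a fractional ideal $J$ on $V$ with $J|_{V_0}=\sO_{V_0}$, and
a model over $\Bl_JV$ with a fundamental bundle, that restrict to $\stY_0$ and
$F_0$ over $V_0$.
\end{lemma}
\begin{proof}
Let $r$ be the rank of $F_0$. Apply Construction~\ref{C:closure} to
$\pi\colon\stZ=B\GL_r\times V\to V$ and the affine morphism
$\stY_0\to\stZ_{V_0}$ given by $F_0$. The sheaf $\pi_*\sB$ is the push-forward of
$\sO_{V_0}$ to $V$, so it is contained in $\sO_V(*D)$. Thus $M^0=\sO_{\stZ}$, and
each $J_m=\pi_*M^m$ is a fractional ideal that equals $\sO_V$ on $V_0$. It
follows that $P=\Bl_{J_m}V$ for sufficiently divisible $m$ and that
$P_{V_0}=V_0\subseteq D_+(t)$. Hence $\stP_{V_0}=\stY_0$. Since $\sB$ has no
$\varpi$-torsion, $\stP\to P$ is a model. The pull-back to $\stP$ of the
universal bundle on $B\GL_r$ extends $F_0$, and it is fundamental by
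Lemma~\ref{L:proj}.
\end{proof}

\section{Nested charts along the boundary}\label{S:nested}

In this section, we replace an \'etale cover of $X$ with an increasing sequence
of finite \'etale covers, each defined near a part of the boundary. The stack
$\stX$ only enters in the final corollary.

\begin{proposition}\label{P:nested}
Let $U\to X$ be a separated, \'etale and surjective morphism of algebraic spaces.
After an admissible blow-up, there exist charts $V_0,\dots,V_n$ of $\oX$, open
subspaces $V_{ij}\subseteq V_i\times_{\oX}V_j$ containing the boundary for
$i<j$, and open and closed subspaces $U_i\subseteq U\times_XV_i^\circ$ such that:
\begin{enumerate}
\item the boundaries $\partial V_0,\dots,\partial V_n$ cover $D$;
\item $U_i\to V_i^\circ$ is finite, \'etale and surjective; and
\item if $i<j$, then $U_i\subseteq U_j$ after pull-back to $V_{ij}^\circ$.
\end{enumerate}
\end{proposition}

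By Zariski's main theorem~\cite[Thm.~16.5]{LMB00}, the space $U$ is open in an
algebraic space $Z$ that is finite over $\oX$. Let $K\subseteq\sO_Z$ be an ideal
with zero set $Z\setminus U$. The first step is to show that every fiber near the
boundary has a point that is not too close to $Z\setminus U$.

\begin{lemma}\label{L:bound}
There is an integer $m_0\geq0$ with the following property. Let $\Lambda$ be a
valuation ring with algebraically closed fraction field. Then every morphism
$\Spec\Lambda\to\oX$ that takes the generic point into $X$ has a lift
$\Spec\Lambda\to Z$ for which $\varpi^{m_0}\in K\Lambda$.
\end{lemma}
\begin{proof}
It is enough to treat morphisms that factor through a given irreducible component
of $\oX$. Let $\eta$ be a geometric generic point of this component and let
$z_1,\dots,z_s$ be the points of $Z_\eta$. Let $T$ be the reduced closure of the
image of $(z_1,\dots,z_s)$ in the $s$-fold fiber product of $Z$ over $\oX$. Then
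$T$ is integral, and it is finite and surjective over the component. The
projections $\sigma_a\colon T\to Z$ define sections of $Z_T\to T$ whose images
are closed and cover the generic fiber.

As $U_T\to T$ is open, the generic fiber is dense in $U_T$, so these sections
cover $U_T$. As $U_T\to T^\circ$ is surjective, the ideal
$\sum_a\sigma_a^{-1}(K)\sO_T$ is admissible. It therefore contains $\varpi^{m_0}$
for some $m_0$. Any morphism $\Spec\Lambda\to\oX$ under consideration lifts to
$T$. The ideals of $\Lambda$ are totally ordered, so one of the ideals
$\sigma_a^{-1}(K)\Lambda$ contains $\varpi^{m_0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:nested}]
\emph{Step 1: the blow-up.}
Choose an \'etale cover $W\to\oX$ with $W$ affine. Using monic equations for a
set of algebra generators, we embed $Z_W$ as a closed subscheme of a scheme $Z^+$
that is finite and free over $W$. Let $n$ be its rank. Put
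\[
L=\prod_{m=m_0+1}^{m_0+n}\bigl(K+\varpi^m\sO_Z\bigr).
\]
This is an admissible ideal on $Z$, and the preimage $L^+\subseteq\sO_{Z^+}$ of
$L\sO_{Z_W}$ is an admissible ideal on $Z^+$. The space $(\Bl_LZ)_W$ is closed in
$B^+=\Bl_{L^+}Z^+$.

The morphism $B^+\to\oX$ is of finite type and is flat over $X$. By the
flattening theorem of Raynaud and Gruson~\cite[5.7.9]{RG71}, there is an
admissible blow-up $\oX'\to\oX$ such that the schematic closure $B'$ of the
interior in $B^+\times_{\oX}\oX'$ is flat over $\oX'$. Then $B'$ is flat and
proper over $W'=W\times_{\oX}\oX'$, and it is finite of rank $n$ over the dense
open subspace $W^\circ$. It is therefore finite and locally free of rank $n$ over
$W'$.

Let $Z'$ be the schematic closure of $Z^\circ$ in $\Bl_LZ\times_{\oX}\oX'$. Then
$Z'_{W'}$ is closed in $B'$. We now replace $\oX$, $Z$ and $K$ with $\oX'$, $Z'$
and $K\sO_{Z'}$. Then the following holds.
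\begin{itemize}
\item[(a)] The morphism $\rho\colon Z\to\oX$ is finite and its geometric fibers
have at most $n$ points. The section $\varpi$ is a non-zero divisor on $Z$, and
$U$ is the locus in $Z^\circ$ where $K$ is the unit ideal.
\item[(b)] The ideal $K+\varpi^m\sO_Z$ is locally principal for
$m_0<m\leq m_0+n$.
\item[(c)] The conclusion of Lemma~\ref{L:bound} holds with the same $m_0$.
\end{itemize}
Here (b) holds because every factor of an invertible ideal is invertible, and (c)
follows from the valuative criterion for the proper morphism $\rho$.

\emph{Step 2: the cut-offs.}
For $m\geq0$, let $A_m\subseteq Z$ be the open locus where $\varpi^m\in K$ and
let $B_m\subseteq Z$ be the open locus where $K\subseteq(\varpi^m)$. We have
\[
A_m\subseteq A_{m+1},\qquad A_m^\circ=U,\qquad
A_m\cap B_{m+1}\cap\partial Z=\emptyset,
\]
where the last equality holds since $\varpi$ is a non-zero divisor. A principal
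ideal in a local ring is generated by a member of any generating set. Hence (b)
gives $A_m\cup B_m=Z$ for $m_0<m\leq m_0+n$.

For $0\leq i\leq n$, put $m_i=m_0+i$ and consider the closed subset
\[
C_i=\partial Z\setminus(A_{m_i}\cup B_{m_i+1}).
\]
If $i<j$, then $C_i\subseteq A_{m_i+1}\subseteq A_{m_j}$, so $C_i$ and $C_j$ are
disjoint. By (a), no fiber of $\rho$ meets all of the $n+1$ sets $C_i$. Thus the
open subspaces $R_i=D\setminus\rho(C_i)$ cover $D$. Over $R_i$, the boundary
$\partial Z$ is the disjoint union of its intersections with $A_{m_i}$ and
$B_{m_i+1}$.

\emph{Step 3: the charts.}
Let $Q$ be the \'etale sheaf $\rho_*\{0,1\}$ on $\oX$. Since $\rho$ is finite,
this sheaf is constructible and its formation commutes with base
change~\cite[VIII~5.6, IX~2.14]{SGA4}. It is thus represented by an algebraic
space that is \'etale and of finite presentation over $\oX$, and a morphism
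$T\to Q$ over $\oX$ is the same thing as an open and closed subspace of $Z_T$.

The subspace $A_{m_i}\cap Z_{R_i}$ defines a section of $\partial Q\to D$ over
$R_i$, which is an open immersion $R_i\to\partial Q$. Let $V_i\subseteq Q$ be the
union of $Q^\circ$ and the image of this section. Then $V_i$ is a chart with
$\partial V_i=R_i$, which gives (i). It carries a universal open and closed
subspace $I_i\subseteq Z_{V_i}$ that coincides with $A_{m_i}$ over the boundary.

We are free to remove from $V_i$ closed subsets that do not meet the boundary.
The image in $V_i$ of the points of $I_i$ that do not map into $A_{m_i}$ is such
a subset. After removing it, $U_i=I_i^\circ$ is open and closed in
$U\times_XV_i^\circ$, and it is finite and \'etale over $V_i^\circ$.

Let $O\subseteq V_i^\circ$ be the open and closed subset over which $U_i$ is
empty. We claim that the closure of $O$ in $V_i$ does not meet the boundary.
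Otherwise, there is a valuation ring $\Lambda$ with algebraically closed fraction
field and a morphism $\Spec\Lambda\to V_i$ that takes the generic point into $O$
and the closed point into $R_i$. By (c), it lifts to $Z_{V_i}$ in such a way that
$\varpi^{m_0}\in K\Lambda$. As $\varpi\Lambda$ is a non-zero proper ideal, the
closed point does not map into $B_{m_i+1}$. It thus maps into $A_{m_i}$, hence
into $I_i$. Since $I_i$ is open, it also contains the image of the generic point,
which contradicts the definition of $O$. We can therefore remove $O$, and this
gives (ii).

Finally, let $i<j$. Over $V_i\times_{\oX}V_j$, the subspace $I_i\setminus I_j$ is
closed in the pull-back of $Z$. It does not meet the boundary because
$A_{m_i}\subseteq A_{m_j}$. The complement $V_{ij}$ of its image satisfies (iii).
\end{proof}

\begin{corollary}\label{C:bundles}
After an admissible blow-up, there exist charts $V_0,\dots,V_n$ of $\oX$ whose
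boundaries cover $D$, open subspaces $V_{ij}\subseteq V_i\times_{\oX}V_j$
containing the boundary, fundamental bundles $E_i$ on $\stX_{V_i^\circ}$ and an
integer $c$, such that for $i<j$ the bundle $E_i$ is a direct summand of
$E_j^{\oplus c}$ over $V_{ij}^\circ$.
\end{corollary}
\begin{proof}
Choose an \'etale cover $U\to X$ with $U$ affine and a fundamental bundle $E$ on
$\stX_U$. Apply Proposition~\ref{P:nested} and let $E_i'$ be the push-forward of
$E|_{\stX_{U_i}}$ along the finite \'etale morphism
$\stX_{U_i}\to\stX_{V_i^\circ}$. This sheaf is locally free and its rank is
locally constant on $V_i^\circ$. Choose $N$ larger than all of these ranks. Let
$E_i$ be the vector bundle of rank $N$ obtained by adding a trivial bundle to
$E_i'$ over each connected component of $V_i^\circ$.

\'Etale-locally on $V_i^\circ$, the cover $U_i$ has a section, so $E_i$ has a
pull-back of $E$ as a direct summand. Hence $E_i$ is fundamental by
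Lemma~\ref{L:summand}. Over $V_{ij}^\circ$, the sheaf $E_i'$ is a direct summand
of $E_j'$. As $\sO$ is a direct summand of $E_j$, we can take $c=N+1$.
\end{proof}

The conclusion of the corollary is preserved by further admissible blow-ups.

\section{Extension across the boundary}\label{S:extension}

\begin{theorem}\label{T:extension}
After an admissible blow-up, there exists a model $\stY\to\oX$. Moreover, there
are charts $V_0,\dots,V_n$ of $\oX$, whose boundaries cover $D$, such that each
$\stY_{V_i}$ has a fundamental bundle.
\end{theorem}
\begin{proof}
Choose $V_i$, $V_{ij}$, $E_i$ and $c$ as in Corollary~\ref{C:bundles}. For
$-1\leq j\leq n$, let $W_j\subseteq\oX$ be the open subspace
$X\cup\partial V_0\cup\dots\cup\partial V_j$. Then $W_{-1}=X$, $W_n=\oX$, and
$V_i$ is a chart of $W_j$ for $i\leq j$. We prove the following statement by
induction on $j$.
\begin{itemize}
\item[$(*_j)$] After an admissible blow-up, there is a model $\stY\to W_j$ and,
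for each $i\leq j$, a fundamental bundle $F_i$ on $\stY_{V_i}$ whose restriction
to the interior is $E_i^{\oplus a_i}$ for some $a_i\geq1$.
\end{itemize}
The stack $\stX$ itself satisfies $(*_{-1})$, and $(*_n)$ is the theorem. Assume
that $\stY\to W_{j-1}$ and $F_0,\dots,F_{j-1}$ satisfy $(*_{j-1})$. Put
\[
V'=V_j\times_{\oX}W_{j-1}.
\]
This is a chart of $W_{j-1}$ and an open subspace of $V_j$ that contains
$V_j^\circ$. Each $V_{ij}$ with $i<j$ is a chart of $V'$. These charts, together
with $V_j^\circ$, form an \'etale cover of $V'$.

\emph{Step 1: a coherent sheaf on $\stY_{V'}$.}
Let $i<j$. Over $V_{ij}^\circ$, we have a decomposition
$E_j^{\oplus ca_i}\cong E_i^{\oplus a_i}\oplus H_i$. Extend $H_i$ to a coherent
sheaf $\overline{H}_i$ on $\stY_{V_{ij}}$. By Lemma~\ref{L:transport}~(i), there
is a coherent sheaf $G_i$ on $\stY_{V'}$ that restricts to $E_j^{\oplus ca_i}$ on
the interior and to $F_i\oplus\overline{H}_i$ over $V_{ij}$. Let $G_j$ be any
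coherent extension of $E_j$ to $\stY_{V'}$ and put $G=G_0\oplus\dots\oplus G_j$.
On the interior, we have $G=E_j^{\oplus a_j}$ with $a_j=1+c\sum_{i<j}a_i$. Over
$V_{ij}$, the bundle $F_i$ is a direct summand of $G$.

\emph{Step 2: a fundamental bundle on $\stY_{V'}$.}
Apply Lemma~\ref{L:flatten} to $G$. We replace $\stY$ with the resulting
modification, extend the admissible blow-up of $W_{j-1}$ to $\oX$, and replace
$G$ and the $F_i$ with their pull-backs. The $F_i$ remain fundamental, and the
quotient $F$ of $G$ by its $\varpi$-power torsion is a vector bundle on
$\stY_{V'}$.

As $F_i$ has no $\varpi$-torsion, it is a direct summand of $F$ over $V_{ij}$.
Over $V_j^\circ$, the bundle $E_j$ is a direct summand of $F$. By
Lemma~\ref{L:summand}, the bundle $F$ is fundamental over an \'etale cover of
$V'$. It is therefore fundamental over $V'$.

\emph{Step 3: extension and gluing.}
By Lemma~\ref{L:extend}, there is a fractional ideal $J$ on $V_j$, equal to $\sO$
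on $V'$, such that $(\stY_{V'},F)$ extends to a model over $\Bl_JV_j$ with a
fundamental bundle $F_j$. Now $V_j\to W_j$ is an \'etale neighborhood of
$W_j\setminus W_{j-1}$. Thus $J$ and $\sO_{W_{j-1}}$ glue to a fractional ideal
on $W_j$. Its blow-up is admissible, is an isomorphism over $W_{j-1}$ and pulls
back to $\Bl_JV_j$. We extend this blow-up to $\oX$ and perform it.

We now have models over $W_{j-1}$ and $V_j$ that agree over $V'$. By
Lemma~\ref{L:glue}, they glue to a model over $W_j$. For $i<j$, the chart $V_i$
maps into $W_{j-1}$, where nothing has changed in this step. Hence the bundles
$F_0,\dots,F_j$ satisfy $(*_j)$.
\end{proof}

\section{Stabilizers along the boundary}\label{S:stabilizers}

The model of Theorem~\ref{T:extension} can have large stabilizers along the
boundary. We remove them by comparing two rates of growth: that of the functions
on an orbit in the interior, and that of the functions on $\GL_r$ that are
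invariant under a stabilizer on the boundary. In this section, $d$ is an integer
such that all stabilizers of $\stX$ have dimension at most $d$.

Let $\Z[x]_{\leq m}$ denote the polynomials of degree at most $m$ in the entries
of an $r\times r$ matrix, and put
\[
P_m={\det}^{-m}\cdot\Z[x]_{\leq(r+1)m}\subseteq\Gamma(\GL_r,\sO).
\]
These are free $\Z$-modules of finite rank that are stable under right
translation. They form an increasing and exhaustive filtration with
$P_mP_{m'}\subseteq P_{m+m'}$.

\begin{lemma}\label{L:growth}
Let $k$ be an algebraically closed field and let $H\subseteq\GL_{r,k}$ be a
smooth closed subgroup of codimension at most $\epsilon$, acting by right
translation. Then
\[
\dim(P_m\otimes k)^H\leq\binom{(r+1)m+\epsilon}{\epsilon}.
\]
\end{lemma}
\begin{proof}
Let $L$ be an affine subspace of the space of matrices that passes through the
identity and whose direction is a complement of the Lie algebra of $H$. The
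multiplication $(L\cap\GL_r)\times H\to\GL_r$ is \'etale at the identity, hence
dominant. An $H$-invariant function is therefore determined by its restriction to
$L\cap\GL_r$. Thus $f\mapsto({\det}^m f)|_L$ embeds $(P_m\otimes k)^H$ in the
space of polynomials of degree at most $(r+1)m$ on $L$, and
$\dim L\leq\epsilon$.
\end{proof}

\begin{proposition}\label{P:stabilizers}
Let $\stY\to V$ be a model with a fundamental bundle. Then there are finitely
many admissible ideals on $\stY$ such that every modification of $\stY$ that
neutralizes them has stabilizers of dimension at most $d$.
\end{proposition}
\begin{proof}
Write $\stY=[Y/G]$ with $G=\GL_r$ and $Y=\Spec_V\sA$. Put $\delta=r^2-d$. We can
assume that $\delta\geq1$, since otherwise there is nothing to prove.

\emph{Step 1: the ideals.}
Choose a coherent $\sO_V$-submodule $M\subseteq\sA$ that contains $1$ and
generates the algebra $\sA$. For a local section $f$ of $\sA$, let
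$\tilde f(y,g)=f(gy)$. There is an integer $e$ such that $\tilde f$ is a section
of $\sA\otimes P_e$ whenever $f$ is a section of $M$. Fix $m$ so large that
\begin{equation}\label{E:growth}
N:=\binom{m+\delta}{\delta}>\binom{(r+1)em+\delta-1}{\delta-1}.
\end{equation}
This is possible since the two sides are polynomials in $m$ of degrees $\delta$
and at most $\delta-1$. The assignment $f\mapsto\tilde f$ defines a homomorphism
\[
\varphi\colon M^m\otimes_{\sO_V}\sO_Y\to P_{em}\otimes_{\Z}\sO_Y.
\]
It is $G$-equivariant if we let $G$ act trivially on $M^m$ and by right
translation on $P_{em}$. For $1\leq l\leq N$, the ideal of $l\times l$ minors of
$\varphi$ is thus $G$-stable and defines an ideal $\sI_l\subseteq\sO_{\stY}$.

Let $y$ be a geometric point of $Y^\circ$. Its orbit has dimension at least
$\delta$. The functions $g\mapsto f(gy)$, for $f$ in $M$, generate the coordinate
ring of the closure of the orbit, so $\delta$ of them are algebraically
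independent. Their monomials of degree at most $m$ are linearly independent and
lie in the image of $\varphi(y)$. Hence $\varphi(y)$ has rank at least $N$. This
shows that $\sI_1,\dots,\sI_N$ are admissible.

\emph{Step 2: invariant vectors.}
Let $\stY'\to V'$ be a modification that neutralizes $\sI_1,\dots,\sI_N$. Then
$\stY'=[Y'/G]$, where $Y'=Y\times_{\stY}\stY'$ is affine over $V'$. Fix a
geometric fiber of $Y'\to V'$, over an algebraically closed field $k$, and let
$y'$ be a $k$-point of this fiber whose stabilizer has maximal dimension. The
orbit of $y'$ is closed, hence affine. The smooth connected group
$H=(G_{y'})^0_{\red}$ is therefore reductive~\cite{Ric77}. We have to show that
$\dim H\leq d$.

The group $H$ acts trivially on the fiber at $y'$ of the invertible ideal
$\sI_l\sO_{Y'}$. Indeed, it acts through a character, and a positive power of
this character is trivial since a power of the ideal comes from $V'$. Consider
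the equivariant homomorphism
\[
\textstyle\bigwedge^l\varphi\colon
\bigwedge^l(M^m)\otimes_{\sO_V}\sO_{Y'}\to
\bigwedge^l(P_{em})\otimes_{\Z}\sI_l\sO_{Y'}.
\]
At $y'$, the group $H$ acts trivially on the source. After trivializing the fiber
of $\sI_l\sO_{Y'}$, the image at $y'$ is thus a subspace
$T_l\subseteq\bigwedge^l(P_{em}\otimes k)$ of $H$-invariant vectors.

Over the strict henselization of $Y'$ at $y'$, choose generators of $M^m$ and
represent $\varphi$ by a matrix. Its ideals of $l\times l$ minors are invertible
for $l\leq N$. Row and column operations therefore bring it to the block diagonal
form $\operatorname{diag}(u_1,\dots,u_N,\varphi')$, where
$u_1\mid u_2\mid\dots\mid u_N$ and $u_N$ divides the entries of $\varphi'$. To
see this, use an entry that generates the ideal of all entries to clear its row
and column, and continue by induction. The product $u_1\cdots u_l$ then generates
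$\sI_l\sO_{Y'}$.

Let $v_1,\dots,v_N\in P_{em}\otimes k$ be the values at $y'$ of the first $N$
vectors in the new basis of the target. Then $v_1\wedge\dots\wedge v_l\in T_l$ is
$H$-invariant for every $l\leq N$. Hence $H$ preserves each subspace
$\langle v_1,\dots,v_l\rangle$ and acts trivially on the successive quotients.
The image of a connected reductive group in a unipotent group is trivial, so $H$
fixes $v_1,\dots,v_N$. Thus $\dim(P_{em}\otimes k)^H\geq N$.

If $\dim H>d$, then $H$ has codimension at most $\delta-1$ in $G$, and
Lemma~\ref{L:growth} contradicts~\eqref{E:growth}.
\end{proof}

\begin{theorem}\label{T:small-model}
After an admissible blow-up, there exists a model over $\oX$ whose stabilizers
have dimension at most $d$.
\end{theorem}
\begin{proof}
Let $\stY$ and $V_0,\dots,V_n$ be as in Theorem~\ref{T:extension}. Apply
Proposition~\ref{P:stabilizers} to each $\stY_{V_i}$. By
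Lemma~\ref{L:transport}~(ii), the resulting ideals are pull-backs of admissible
ideals on $\stY$. By Lemma~\ref{L:blowup}, there is a modification of $\stY$ that
neutralizes all of these. Its stabilizers have dimension at most $d$ over $X$ and
over every $V_i$, hence everywhere.
\end{proof}

\section{Compactification of stacks}\label{S:compactification}

Let $S$ be an algebraic space and let $\stX$ be an algebraic stack of finite type
over $S$ with an \LR{} moduli space $X$ that is separated over $S$.

\begin{definition}
A \emph{compactification} of $\stX$ over $S$ is an \LR{} moduli space
$\ostX\to\oX$ with $\oX$ proper over $S$, together with an effective Cartier
divisor $D\subseteq\oX$ whose pull-back to $\ostX$ is an effective Cartier
divisor, and an identification of $\stX\to X$ with the restriction of
$\ostX\to\oX$ to the complement of $D$.
\end{definition}

\begin{theorem}\label{T:main}
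The stack $\stX$ has a compactification $\ostX\to\oX$ over $S$. If the
stabilizers of $\stX$ have dimension at most $d$, then we can arrange that the
same holds for $\ostX$. If $X$ is given as an open subspace of a proper $S$-space
$X_1$, then we can also arrange that $\oX$ is a blow-up of $X_1$ with center
outside $X$.
\end{theorem}
\begin{proof}
The space $X$ is separated and of finite type over $S$, so it is open in some
proper $S$-space $X_1$ by~\cite[Thm.~1.2.1]{CLO12}. After blowing up the
complement of $X$, we are in Setup~\ref{SE:main}. The model of
Theorem~\ref{T:small-model} is the required compactification.
\end{proof}

\begin{remark}
If $X$ is quasi-projective over a field, then $\oX$ can be chosen projective. If
$X$ is proper over an open subspace $S_0\subseteq S$, then $X$ is closed and
dense in $\oX_{S_0}$, so $\ostX_{S_0}=\stX$. For example, every stack with a
proper \LR{} moduli space over $\Z[1/N]$, or over the fraction field of a
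discrete valuation ring, extends to such a stack over $\Z$, or over the valuation
ring.
\end{remark}

\begin{corollary}\label{C:finite}
An algebraic stack of finite type with finite diagonal over $S$ is a
schematically dense open substack of a proper $S$-stack with finite diagonal.
\end{corollary}
\begin{proof}
The coarse moduli space is separated~\cite[Thm.~6.12]{Ryd13} and is an \LR{}
moduli space by Proposition~\ref{P:examples}. Apply Theorem~\ref{T:main} with
$d=0$. Then $\ostX$ has affine and quasi-finite diagonal and has an adequate
moduli space. By~\cite[Thm.~8.3.2]{Alp14}, the morphism $\ostX\to\oX$ is then a
separated coarse moduli space. It is also universally closed and of finite type,
so $\ostX$ is proper over $S$ and its diagonal is finite.
\end{proof}

\begin{theorem}\label{T:morphisms}
Let $f\colon\stX\to\stY$ be an $S$-morphism to an algebraic stack with affine
diagonal over $S$.
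\begin{enumerate}
\item There is a factorization $\stX\to\stP\to P\to\stY$ of $f$ in which
$P\to\stY$ is proper and representable, $\stP\to P$ is an \LR{} morphism, and
$\stX$ is the preimage in $\stP$ of an open substack of $P$.
\item If $\stY$ has an \LR{} moduli space $Y$ that is proper over $S$, then $f$
extends to a compactification of $\stX$.
\item Given two compactifications of $\stX$, there is a third that maps to both
by morphisms extending the identity of $\stX$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a compactification $\ostX\to\oX$ and put $\stZ=\ostX\times_S\stY$. The
graph $\stX\to\stZ$ is affine and of finite type, since this holds for the
diagonal of $\stY$ and for $\stX\to\ostX$. Put $W=\oX\times_S\stY$ in case (i)
and $W=\oX\times_SY$ in case (ii). Then $\pi\colon\stZ\to W$ is locally
fundamental and universally closed. Apply Construction~\ref{C:closure} with
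$W_0=W$ and $\stY_0=\stX$.

By Theorem~\ref{T:invariants}, the morphism
$\Spec_{\stZ}\sA_0\to\Spec_W\pi_*\sA_0$ is surjective and its target is of finite
type over $W$. As its source is universally closed over $W$, the algebra
$\pi_*\sA_0$ is finite over $\sO_W$. Hence $P\to W$ is proper and representable.
Since $\stX$ is the preimage of $D_+(t)$, this proves (i).

In case (ii), $P$ is an algebraic space that is proper over $S$. The open
subspace $D_+(t)$ is a separated adequate moduli space of $\stX$ and thus equals
$X$~\cite[Thm.~7.2.1]{Alp14}. As $t$ is a non-zero divisor in $\sA$, a suitable
power of $t$ defines an effective Cartier divisor on both $P$ and $\stP$. So
$\stP\to P$ is a compactification of $\stX$, and it maps to both $\stY$ and
$\ostX$. This proves (ii). Taking $\ostX$ and $\stY$ to be the two given
compactifications proves (iii).
\end{proof}

\begin{theorem}\label{T:char0}
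Let $\stX$ be an algebraic stack with affine diagonal, of finite type over a
field $k$ of characteristic zero. The following are equivalent.
\begin{enumerate}
\item $\stX$ is $\Theta$-reductive and S-complete.
\item $\stX$ has a separated good moduli space.
\item $\stX$ is the complement of an effective Cartier divisor in a stack $\ostX$
of finite type over $k$ with affine diagonal and proper good moduli space.
\end{enumerate}
If these conditions hold and $\stX$ is smooth, then $\stX$ has a smooth
compactification whose reduced boundary is a simple normal crossings divisor and
whose stabilizers have the same maximal dimension as those of $\stX$.
\end{theorem}
\begin{proof}
The equivalence of (i) and (ii) is~\cite[Thm.~A]{AHH23}. That (ii) implies (iii)
follows from Proposition~\ref{P:examples} and Theorems~\ref{T:invariants}
and~\ref{T:main}. If (iii) holds, then $\stX\to\ostX$ is affine, so $\stX$ has a
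good moduli space that is affine over that of
$\ostX$~\cite[Lem.~4.14]{Alp13}. This gives (ii).

Assume that $\stX$ is smooth and let $\stY_0$ be a compactification as in
Theorem~\ref{T:main}. It is reduced since $\stX$ is schematically dense in it.
Resolution of singularities and principalization of ideals in characteristic zero
are given by sequences of blow-ups that commute with smooth
morphisms~\cite[Thms.~3.35, 3.36]{Kol07}, so they apply to stacks. We obtain a
sequence of admissible blow-ups $\stY_s\to\dots\to\stY_0$ such that $\stY_s$ is
smooth and its reduced boundary has simple normal crossings.

Using Lemma~\ref{L:blowup} for one center at a time, we find an open substack of
each $\stY_i$ that is a compactification of $\stX$. The last of these is smooth
with simple normal crossings boundary. It is representable over $\stY_0$, so the
bound on the stabilizers is preserved.
\end{proof}

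Our first example shows that the blow-up in Theorems~\ref{T:extension}
and~\ref{T:main} cannot be omitted. It uses the relation between torsion in
$H^2(X,\Gm)$ and quotient stacks, cf.~\cite[Thm.~3.6]{EHKV01}.

\begin{example}\label{E:blowup}
Let $k$ be a field of characteristic zero, let
$X_1=\Spec k[x,y,z,\varepsilon]/(\varepsilon^2)$ and let $X\subset X_1$ be the
complement of the origin. The \v{C}ech cocycle $1+\varepsilon/(xyz)$ on the
standard affine cover defines a class $\alpha\in H^2(X,\Gm)$. Let $\stX\to X$ be
the corresponding $\Gm$-gerbe. This is a good moduli space with affine diagonal.

Let $V\to X_1$ be a connected affine \'etale neighborhood of the origin and let
$V^*$ be the preimage of $X$. Then
\[
H^2(V^*,\Gm)=H^2(V^*_{\red},\Gm)\oplus\varepsilon H^2(V^*_{\red},\sO),
\]
and the class of $1/(xyz)$ in the $\Q$-vector space $H^2(V^*_{\red},\sO)$ is
non-zero. So $\alpha|_{V^*}$ has infinite order. If $\stX_{V^*}$ had a vector
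bundle on which the stabilizers act faithfully, then the determinant of one of
its weight spaces would be a line bundle of non-zero weight, and $\alpha|_{V^*}$
would be torsion. Hence $\stX$ is not a global quotient stack, and it is not the
restriction of any \LR{} moduli space over $X_1$.
\end{example}

The second example shows that in positive characteristic one has to leave the
class of good moduli spaces.

\begin{example}\label{E:wild}
Let $k$ be algebraically closed of characteristic $p$. Let $T$ be the torus over
$X=\Spec k[x]$ obtained by Weil restriction of $\Gm$ along the Artin--Schreier
cover $u^p-u=x$. Then $\stX=BT\to X$ is a good moduli space. Suppose that it had
a compactification $\ostX\to\oX$ that is a good moduli space, and put
$K=k((1/x))$. The point $\Spec K\to X$ extends to $\Spec k[[1/x]]\to\oX$.

By~\cite[Thm.~4.12]{AHR20}, the stack $\ostX$ is of the form $[\Spec A/G]$, with
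$G$ linearly reductive over $k$, over an \'etale neighborhood of the image of the
closed point. We thus obtain a representable morphism $BT_K\to BG$. By Nagata's
theorem~\cite[IV, \S3, 3.6]{DG70}, the group $G^0$ is diagonalizable and $G/G^0$
has order prime to $p$. As $T$ is connected, the induced $G/G^0$-torsor on $BT_K$
comes from $K$, so it is trivial over an extension $L/K$ of degree prime to $p$.
Then $T_L$ embeds in $G^0_L$ and is therefore split. This is impossible, because
the splitting field $K(u)$ of $T_K$ has degree $p$ over $K$.
\end{example}

\end{document}
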